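\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsthm,enumitem,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\bv}{\mathbf v}
\newcommand{\br}{\mathbf r}
\newcommand{\bg}{\mathbf g}
\newcommand{\f}{\mathbf f}
\newcommand{\ve}{\varepsilon}
\newcommand{\mT}{\mathcal T}
\newcommand{\mL}{\mathcal L}
\newcommand{\mS}{\mathcal S}
\newcommand{\mN}{\mathcal N}
\newcommand{\mM}{\mathcal M}
\newcommand{\mU}{\mathcal U}
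\newcommand{\mH}{\mathcal H}
\newcommand{\mF}{\mathcal F}
\newcommand{\sD}{\mathsf D}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title{On the zeroth law of turbulence for a fixed large-scale force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inviscid limit of the three-dimensional periodic Navier--Stokes equations is studied for a force that depends neither on time nor on the viscosity. We show that there is such a force, with finitely many Fourier modes, for which the equations have a smooth steady solution at every small viscosity, with uniformly bounded velocity and with energy dissipation converging to a positive number. The same holds for an open set of forces in a symmetry class. The solutions have a fixed nonzero mean velocity; equivalently, they are mean-zero travelling waves under a fixed time-periodic force. They attain the scaling of the Doering--Foias bound and carry a constant energy flux across a diverging range of unforced wavenumbers. The associated trajectory statistical solutions converge without passing to a subnet, and the limit is not carried by weak solutions of the Euler equations. The proof rests on two subelliptic estimates that are uniform in the hydrostatic limit.
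\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Statistical solutions of the Navier--Stokes equations were introduced by Foias and Prodi \cite{Foias72,FP76} and by Vishik and Fursikov \cite{VF} to give a meaning to the ensemble averages of turbulence theory. Bronzi, Mondaini and Rosa placed them in an abstract framework \cite{BMR16} and proved general convergence theorems \cite{BMR24}. In particular, for a fixed initial measure, trajectory statistical solutions in three dimensions converge along a subnet, as the viscosity $\nu$ vanishes, to a measure carried by dissipative solutions of the Euler equations. Compactness arguments of this kind do not address the prediction that motivates the limit. According to the \emph{zeroth law of turbulence} \cite{Frisch}, a fluid driven by a fixed large-scale force keeps a bounded mean energy, and a mean dissipation rate bounded away from zero, as $\nu\to0$.

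The rigorous theory has mostly provided upper bounds and conditional statements. For a force of fixed shape, the mean dissipation rate is at most $c_1U^3+c_2\nu U^2$, where $U$ is the root mean square velocity \cite{Foias97,CKG,DF}. For a force with finitely many Fourier modes, Foias, Manley, Rosa and Temam proved that a stationary statistical solution has an energy cascade \emph{provided} that its Taylor wavenumber is much larger than the forced wavenumbers \cite{FMRT,Rosa02}; see also \cite{DG}. This leaves the question of whether any fixed force of this type admits solutions with the predicted behavior.

We answer this question affirmatively. Our main result, Theorem \ref{thm:main}, provides a trigonometric polynomial $\f$ on $\TT^3$ such that, for \emph{every} small $\nu>0$, the equations
\begin{equation}\label{nse}
(\bv\cdot\nabla_x)\bv+\nabla_x p=\nu\Delta_x\bv+\f,\qquad \nabla_x\cdot\bv=0,\qquad \fint_{\TT^3}\bv\,dx=e_1,
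\end{equation}
have a smooth solution $\bv^\nu$ with
\[
\sup_\nu\|\bv^\nu\|_{L^\infty}<\infty,\qquad \lim_{\nu\to0}\,\nu\fint_{\TT^3}|\nabla_x\bv^\nu|^2\,dx>0 .
\]
The conclusion persists under small perturbations of $\f$ in a symmetry class. Corollary \ref{cor:stat} gives the consequences for the energy cascade and for statistical solutions.

Anomalous dissipation on a finite time interval was first obtained for the forced equations by Bru\`e and De Lellis \cite{BDL}; see \cite{BCCDS,JS,CP,Li} for further developments. The closest earlier result is due to Cheskidov \cite{Ch}, who attained the Doering--Foias bound for long-time averages along a sequence $\nu_j\to0$, with time-dependent forces $\f^{\nu_j}$ converging in $C(\RR;L^2)$. He points out that no example was known for time-independent forces, even if their shapes are only required to converge in $L^2$. In these constructions the force drives a mixing flow at arbitrarily small scales. Here the force has no small scales, so the flow has to sustain them by itself.

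The solutions consist of horizontal layers of thickness of order $\sqrt\nu$, sliding over one another with relative speeds of order one, inside a meandering current. The curvature of the current converts differences of streamwise velocity into cross-stream motion. A forced wave, refracted by that motion, transports streamwise momentum between the layers and restores the differences. The first effect is related to short-wave centrifugal instability \cite{Bayly} and the second to the generation of mean flows by waves \cite{CL,PM}.

The main difficulty is to obtain exact solutions, since no error can be absorbed into the force. The layers obey, in the limit, the hydrostatic equations with vertical viscosity only. These equations lose derivatives, and their Cauchy problem is in general ill-posed in Sobolev spaces; see \cite{Renardy,GMV}. We show that the \emph{steady} problem is nevertheless subelliptic near suitable profiles, uniformly in the thickness of the layers. This follows from Theorems \ref{thm:OS} and \ref{thm:Sq}, which concern Orr--Sommerfeld and Squire operators with variable coefficients. Their proofs use Arnold's multiplier \cite{Arnold} and H\"ormander's method of localizing estimates \cite{Hor}. Related multipliers appear for the hydrostatic equations in \cite{Brenier,MW}. For parallel flows, estimates with the same scaling are known from the theory of enhanced dissipation \cite{BCZ,IMM,LWZ,BCJ}.

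We stress what is not proved. The result concerns particular solutions, and we make no claim that they are stable or that other solutions obey the zeroth law. The number of Fourier modes of $\f$ is not computed. Finally, the mean velocity in \eqref{nse} is not zero. A Galilean transformation removes it, at the cost of making the force periodic in time.

Section \ref{sec:prelim} fixes the notation and the class of profiles. Section \ref{sec:est} contains the two general estimates. In Section \ref{sec:app} they are applied to the inviscid limit.

\section{Preliminaries}\label{sec:prelim}

\subsection{Functional setting}\label{sub:fun}

Let $\TT=\RR/2\pi\ZZ$. Fix $\mu>0$ and a smooth function $h$ on $\TT$ with $|h'|\le1/2$; they are chosen in Section \ref{sub:approx}. For a large integer $M$, let $\lambda=1/M$. We consider functions of
\[
(t,y,z)\in(\RR/2\pi M\ZZ)\times\TT^2,\qquad\text{and write }\sigma=\lambda t\in\TT .
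\]
The variable $t$ is a rescaled space variable. Set $b=(1,h'(\sigma))$, $\xi=(-h'(\sigma),1)$ and $J=|b|$. Given parameters $\delta,\ve\in[0,\lambda]$ and $\Lambda\in[\mu/2,2\mu]$, define
\[
\nabla=(\partial_1,\partial_2)=\xi\,\partial_y+\delta e_1\partial_t,\qquad \nabla_\ve=(\ve\nabla,\partial_z),\qquad \Delta_\ve=\nabla_\ve\cdot\nabla_\ve .
\]
The components of $\nabla_\ve$ commute and are skew-adjoint. The averages in $z$ and in $y$ are denoted by $\av{\cdot}$ and $\Pi_0$. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_{H^a_z}$ for the norm of $L^2_{t,y}H^a_z$. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ never depend on $\lambda,\delta,\ve,\Lambda$ or on a frequency, and $\lambda$ is always assumed small in terms of the fixed data.

When $\delta=M/m$ with $m$ an integer, we also use the coordinates
\[
X=(t/\delta,\;y+mh(\sigma))\in(\RR/2\pi m\ZZ)\times\TT,\qquad\text{in which }\ \nabla=\nabla_X,\quad \partial_t=\delta^{-1}b\cdot\nabla .
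\]
Although the field $\delta^{-1}b$ is large, all its derivatives in $X$ are $O(\lambda)$. In this case all norms are taken with respect to $dX\,dz$, which is a constant multiple of $dt\,dy\,dz$. The spaces $H^j$ refer to the variables $(X,z)$, so that the Sobolev constants do not depend on $m$. We set
\[
\|f\|_j=\|f\|_{H^j}+\|\nabla_\ve f\|_{H^j},\qquad \sD=(1-\Delta_X)^{1/2},
\]
and note that $\|fg\|_1\lesssim\|f\|_1\|g\|_3$. If $\Pi$ is a Fourier multiplier in $X$ with symbol $\varphi(\cdot/k)$, where $\varphi\in C_c^\infty$, then an integration by parts in its kernel gives the standard bound
\begin{equation}\label{comm}
\|[\Pi,a]\nabla f\|\lesssim\|\nabla a\|_{L^\infty}\|f\| .
\end{equation}
The same holds for multipliers and derivatives in $y$ alone.

\subsection{Stable profiles and admissible coefficients}

\begin{definition}
A smooth even function $V_*$ on $\TT$ is a \textbf{stable profile} if
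\begin{enumerate}[label=(\roman*)]
\item $V_*(\pi/2)=0$, and $-V_*'/\sin z$ and $K_*=-V_*''/V_*$ extend to smooth positive functions on $\TT$;
\item the lowest eigenvalue of $-\partial_z^2-K_*$ on odd functions is positive.
\end{enumerate}
\end{definition}

The function $\cos z$ just fails condition (ii). Fix a stable profile $V_*$. A pair $(\rho,V)$ of even functions of $z$ is called \textbf{near $V_*$} if $\|\rho-1\|_{C^5}+\|V-V_*-\gamma\|_{C^5}\le\eta_*$ for some constant $|\gamma|\le1$. Here $\eta_*>0$ is small and depends only on $V_*$. For such a pair put
\[
s=V/\rho,\qquad \alpha=\rho''/\rho .
\]
Then $-s'\sim\sin z$ on $[0,\pi]$, and $V''-\alpha V$ has exactly one zero there, which is simple. If $s_0$ is the value of $s$ at that zero, then
\begin{equation}\label{defK}
V''-\alpha V=-\rho K(s-s_0),
\end{equation}
where $K$ is even and close to $K_*$ in $C^2$. The map $(\rho,V)\mapsto(K,s_0)$ is Lipschitz from $C^5$ to $C^1\times\RR$. Also, $-\partial_z^2+\alpha$ and $-\partial_z^2+\alpha-K$ are uniformly positive on odd functions.

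\begin{definition}
Smooth functions $(\rho,V,W)$ of $(t,y,z)$ are \textbf{admissible} if $(\rho,V)(t,y,\cdot)$ is near $V_*$ for all $(t,y)$, the function $W$ is odd in $z$, and
\[
\rho_t+V_y+W_z=0,\qquad \sup_{t,y}\|\partial_{t,y}(\rho,V)\|_{C^5_z}\lesssim\lambda .
\]
\end{definition}

In particular $W=O(\lambda)$. To admissible coefficients we associate the operator
\[
\mT=\rho\,\partial_t+V\partial_y+W\partial_z-\lambda\Lambda\Delta_\ve .
\]

\section{Subelliptic estimates near a stable profile}\label{sec:est}

We start with two inviscid estimates for functions of $z\in[0,\pi]$. Let $(\rho,V)$ be near $V_*$, let $c\in\RR$ and $\kappa\ge0$, and let $\ell>0$ be small. Put $|f|_\kappa=\|f'\|+\kappa\|f\|$, and let $\|\cdot\|_{*,\ell}$ be the norm dual to $\|f\|+\ell|f|_\kappa$. For odd functions, the test functions vanish at $0$ and $\pi$. Let $z_c\in[0,\pi]$ minimize $|s-c|$, and set $d=\sin z_c$ and $\zeta(z)=|z-z_c|+|s(z_c)-c|^{1/2}$. Since $-s'\sim\sin z$,
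\begin{equation}\label{geom}
|s-c|\sim\zeta(d+\zeta),\qquad \sin z\le d+\zeta .
\end{equation}
Both lemmas are uniform in $c,\kappa,\ell$. Their coefficients are real, so in the proofs all functions may be taken real.

\begin{lemma}\label{lem:scalar}
If $\tau$ is even and $(s-c)\tau=R+G$, then
\[
\|\tau\|+\ell^{-1/2}\|\tau\|_{L^1}\lesssim\mN:=\ell|\tau|_\kappa+\ell^{-2}\|R\|_{*,\ell}+\ell^{-3/2}\|G\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Let $Y=\|(1+|z-z_c|/\ell)\tau\|$, so that $\|\tau\|_{L^1}\lesssim\ell^{1/2}Y$. Testing with $\operatorname{sgn}(s-c)\min\{1,|z-z_c|/\ell\}\tau$ gives
\[
\int_{|z-z_c|\ge\ell}|z-z_c|^2\tau^2\lesssim\ell^2\mN(Y+\mN).
\]
The integral of $\tau^2$ over $|z-z_c|<\ell$ is at most $2\ell\|\tau\|_{L^\infty}^2\lesssim\ell Y^2+\mN Y$. Hence $Y\lesssim\mN$.
\end{proof}

\begin{lemma}\label{lem:ray}
Let $\psi$ be odd, $\Omega=\psi''-(\kappa^2+\alpha)\psi$ and $R=(s-c)\Omega+K(s-s_0)\psi$. Then
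\[
\|\Omega\|+\ell^{-3/4}|\log\ell|^{-1}\|\psi\|\lesssim\mN:=\ell|\Omega|_\kappa+\ell^{-2}\|R\|_{*,\ell}.
\]
\end{lemma}

\begin{proof}
We have $\|\psi''\|+(1+\kappa^2)\|\psi\|\lesssim\|\Omega\|$ and $\|\psi'''\|\lesssim\|\Omega'\|$. If $\kappa\ell\ge1$, then $\|\Omega\|\le\mN$ and $\|\psi\|\lesssim\ell^2\mN$. If $|c|$ is large, testing with $\Omega$ gives $\|\Omega\|^2\lesssim\ell^2\mN(\|\Omega\|+\mN)$, so $\|\Omega\|\lesssim\ell\mN$. We may therefore assume that $\kappa\ell<1$ and $|c|\lesssim1$.

Define $r>0$ by $r^2(d+r)=\ell^3$, and let $\varpi=r(d+r)$. Then $\ell^{3/2}\lesssim r\le\ell$ and $\ell^2\le\varpi\lesssim\ell^{3/2}$, and
\begin{equation}\label{Rtest}
\Big|\int R\phi\Big|\lesssim\varpi\mN(\|\phi\|+r\|\phi'\|),\qquad\phi\in H^1_0(0,\pi).
\end{equation}
Let $I=\{z\in[0,\pi]:|z-z_c|\le r\}$ if $\zeta(z_c)\le r$, and $I=\emptyset$ otherwise. Thus $\zeta\ge r$ off $I$, while $\zeta\le2r$ and $|s-c|\lesssim\varpi$ on $I$. Put $a=c-s_0$, $\mathcal A=-\partial_z^2+\kappa^2+\alpha-K$ and $q=\Omega+K\psi=-\mathcal A\psi$. Then $\|q\|\sim\|\Omega\|$ and
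\begin{equation}\label{Rq}
R=(s-c)q+aK\psi .
\end{equation}
With $\mM=\mN+(\mN\|q\|)^{1/2}$, Agmon's inequality gives $\|q\|_{L^\infty}+\|\psi''\|_{L^\infty}\lesssim r^{-1/2}\mM$.

\emph{Step 1: the critical layer.} Suppose that $I\neq\emptyset$. Let $\phi$ be a bump of mass one and width comparable to $r$, supported in the first or in the last third of $I$. Testing \eqref{Rq} with $\phi/K$ gives $|a\int\psi\phi|\lesssim r^{-1/2}\varpi\mM$. On $I$, the function $\psi$ differs from an affine function by $O(r^{3/2}\mM)$, and an affine function is controlled by these two averages. Since $r^2\le\varpi$, we obtain
\begin{equation}\label{layer}
|a|\,\|\psi\|_{L^\infty(I)}\lesssim r^{-1/2}\varpi\mM .
\end{equation}

\emph{Step 2: the exterior.} Let $\psi_0\in H_0^1(0,\pi)$ equal $\psi$ on $I$ and solve $\psi_0''=\kappa^2\psi_0$ off $I$. By the maximum principle, $|a|\|\psi_0\|_{L^\infty}$ obeys the bound \eqref{layer}. Set $\psi_1=\psi-\psi_0$, $Q=\|\psi_1'\|+\|\psi_1/\zeta\|$ and $\mU=\rho(s-c)$. By \eqref{defK}, off $I$ we have
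\[
\frac R{s-c}=\psi_1''-\kappa^2\psi_1-\frac{\mU''}{\mU}(\psi_1+\psi_0).
\]
Multiplying by $-\psi_1$ and integrating over $I^c$ gives
\[
\int\mU^2\Big|\Big(\frac{\psi_1}{\mU}\Big)'\Big|^2+\kappa^2\int\psi_1^2=-\int\frac{R\psi_1}{s-c}-\int\frac{\mU''}{\mU}\psi_0\psi_1 .
\]
Here $|\mU|\sim\zeta(d+\zeta)$ and $|\mU'|\lesssim d+\zeta$. On each component of $I^c$, the function $f=\psi_1/\mU$ vanishes at both ends and satisfies Hardy's inequalities $\int\zeta^{2i}f^2\le4\int\zeta^{2i+2}f'^2$, $i=0,1$. Hence the left-hand side is $\gtrsim Q^2$.

For $\phi=\psi_1/(s-c)$ we have $\|\phi\|+r\|\phi'\|\lesssim Q/(d+r)$, so the first term on the right is $O(r\mN Q)$ by \eqref{Rtest}. The second is $O((d+r)^{-1/2}\|\psi_0\|_{L^\infty}Q)$. Thus $|a|Q\lesssim\varpi^{1/2}\mM$. Since $\|1/(s-c)\|_{L^2(I^c)}\lesssim r^{1/2}/\varpi$, it follows that
\begin{equation}\label{ext}
|a|\,\|\psi\|_{L^\infty}\lesssim\varpi^{1/2}\mM,\qquad |a|\,\|\psi/(s-c)\|_{L^2(I^c)}\lesssim\mM .
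\end{equation}

\emph{Step 3: conclusion.} Let $\chi$ be a smooth function of $\zeta/r$, equal to $0$ for $\zeta\le2r$ and to $1$ for $\zeta\ge3r$. By \eqref{Rq},
\begin{equation}\label{qtest}
\int q\phi=\int(1-\chi)q\phi+\int R\frac{\chi\phi}{s-c}-a\int K\frac{\chi\psi\phi}{s-c}.
\end{equation}
Take $\phi=q$. Since $\chi/(s-c)=O(1/\varpi)$, with derivative $O(1/(r\varpi))$, we get $\|q\|^2\lesssim\mM^2+\mM\|q\|$. Hence $\|q\|\lesssim\mM$, and therefore $\|q\|\lesssim\mN$ and $\mM\lesssim\mN$.

Next take $\phi=\mathcal A^{-1}\psi$, so that the left-hand side of \eqref{qtest} is $-\|\psi\|^2$. We have $|\phi'|\lesssim\|\psi\|$ and $|\phi|\lesssim(d+\zeta)\|\psi\|$. Thus $\chi\phi/(s-c)$ is $O(\|\psi\|/\zeta)$, with derivative $O(\|\psi\|/\zeta^2)$. The first two terms on the right are $O(r^{-1/2}\varpi\mN\|\psi\|)$, and the third is $O(\varpi^{1/2}|\log r|\mN\|\psi\|)$ by \eqref{ext}. As $r^{-1/2}\varpi\lesssim\varpi^{1/2}\lesssim\ell^{3/4}$, the proof is complete.
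\end{proof}

We turn to variable coefficients. In the next two theorems, $(\rho,V,W)$ is admissible, $k\ge1$, the unknown is smooth, and its frequencies $k'$ in $y$ satisfy $k/2\le|k'|\le2k$. We set
\[
\ell=\ell_k=(\lambda/k)^{1/4},\qquad\Gamma=k\ell^2=\lambda\ell^{-2}.
\]

\begin{theorem}\label{thm:OS}
If $\psi$ is odd in $z$ and $\mT\Delta_\ve\psi-\rho_{zz}\psi_t-V_{zz}\psi_y=F$, then
\[
\|\Delta_\ve\psi\|+\ell\|\nabla_\ve\Delta_\ve\psi\|+\ell^{-13/25}\|\psi\|_{H^{3/5}_z}\lesssim\lambda^{-1}\ell^2\|F\| .
\]
\end{theorem}

\begin{proof}
Let $\Omega=(\Delta_\ve-\alpha)\psi$ and $E=\Gamma^{-1}\|F\|$. We have $\|\psi\|+\|\nabla_\ve\psi\|+\|\nabla_\ve^2\psi\|\lesssim\|\Omega\|$ and $\|\Omega_y\|\lesssim k\|\Omega\|$. By \eqref{defK}, the equation reads
\begin{equation}\label{resid}
\mathcal R:=(\partial_t+s\partial_y)\Omega+K(s-s_0)\psi_y
=\rho^{-1}\big(F+\lambda\Lambda\Delta_\ve^2\psi-W\Delta_\ve\psi_z\big)-(\alpha_t+s\alpha_y)\psi .
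\end{equation}

\emph{Step 1: Arnold's multiplier.} With $q=\Omega+K\psi$ and $\mathcal X=\partial_t+s_0\partial_y$, we have
\[
\mathcal R=\mathcal X\Omega+(s-s_0)(q_y-K_y\psi).
\]
Multiply by $q/K=\Omega/K+\psi$ and integrate. The derivatives of $s,s_0,K,\alpha$ in $t$ and $y$ are $O(\lambda)$. Hence the second summand, and the term $\int\mathcal X\Omega\,\Omega/K$, contribute $O(\lambda\|\Omega\|^2)$. So does
\[
\int\mathcal X\Omega\,\psi=\int\big(\nabla_\ve\psi\cdot\nabla_\ve\mathcal X\psi+\alpha\psi\,\mathcal X\psi-\partial_ys_0\,\Omega\psi\big),
\]
because $[\partial_z,\mathcal X]=0$ and $[\ve\nabla,\mathcal X]=(\lambda h''e_1+\nabla s_0)\ve\partial_y$. On the right of \eqref{resid}, the viscous term contributes $-\lambda\Lambda\int|\nabla_\ve\Omega|^2/(\rho K)$, up to $O(\lambda\|\Omega\|(\|\Omega\|+\|\nabla_\ve\Omega\|))$. Dividing by $\Gamma$, we obtain
\begin{equation}\label{arnold}
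\ell^2\|\nabla_\ve\Omega\|^2\lesssim\ell^2\|\Omega\|^2+E\|\Omega\| .
\end{equation}

\emph{Step 2: windows.} Let $\chi(t,y)$ be a real trigonometric polynomial with frequencies at most $\Gamma$, such that $\|\chi\|_{L^2}=1$ and $\|\operatorname{dist}(\cdot,0)\chi\|_{L^2}\lesssim\Gamma^{-1}$. It suffices to take as Fourier coefficients a fixed even bump dilated by $\Gamma$, and to normalize. Let $\chi_p$ be its translate to the point $p=(t_0,y_0)$. For a family $f_p$, write $\tn{f_p}^2=\int\|f_p\|^2dp$. Then $\tn{\chi_pf}=\|f\|$, and likewise for the norms $H^a_z$. Each derivative falling on $\chi_p$ costs a factor $\Gamma$. If a coefficient $a$ has Lipschitz constant $O(\lambda)$ in $(t,y)$, and $a_p$ is its value at $p$, then
\begin{equation}\label{freeze}
\tn{(a-a_p)\chi_pf}\lesssim\lambda\Gamma^{-1}\|f\|=\ell^2\|f\| .
\end{equation}

Extend $|\cdot|_\kappa$ and $\|\cdot\|_{*,\ell}$ to functions of $(t,y,z)$ by square summation over the modes $e^{i(\omega t+k'y)}$, with $\kappa=\ve(k+\delta|\omega|)$. If $|k'|\sim k$, this $\kappa$ is comparable to $\ve|\xi_pk'+\delta\omega e_1|$ for every $p$. It changes by a bounded factor when $\omega$ is shifted by at most $\Gamma$. By Plancherel's theorem in $p$, the map $f\mapsto(\chi_pf)_p$ is therefore bounded for both quantities. From \eqref{resid},
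\begin{equation}\label{resbound}
\Gamma^{-1}\|\mathcal R\|_{*,\ell}\lesssim E+\ell\|\nabla_\ve\Omega\| .
\end{equation}

\emph{Step 3: freezing.} Let $\widetilde\Pi$ be the projection onto $k/4\le|k'|\le4k$, and let $\Delta^p_\ve$ be $\Delta_\ve$ with $\xi$ frozen at $p$. Define
\[
\Omega_p=\widetilde\Pi(\chi_p\Omega),\qquad\psi_p=(\Delta_\ve^p-\alpha_p)^{-1}\Omega_p .
\]
The function $\chi_p(\Delta_\ve-\alpha_p)\psi$ is fixed by $\widetilde\Pi$, so \eqref{freeze} gives $\tn{\Omega_p-\chi_p\Omega}\lesssim\ell^2\|\Omega\|$. Moreover,
\[
(\Delta_\ve^p-\alpha_p)(\chi_p\psi)-\chi_p\Omega=\chi_p(\Delta_\ve^p-\Delta_\ve)\psi+[\Delta^p_\ve,\chi_p]\psi+(\alpha-\alpha_p)\chi_p\psi .
\]
Each term is $O(\ell^2\|\Omega\|)$ in $\tn{\cdot}$. For the commutator we use $\ve^2(k\|\nabla\psi\|+k^2\|\psi\|)\lesssim\|\Omega\|$. Hence $\tn{\psi_p-\chi_p\psi}\lesssim\ell^2\|\Omega\|$. It follows that
\[
(\partial_t+s_p\partial_y)\Omega_p+K_p(s-s_0)_p\,\partial_y\psi_p=\widetilde\Pi(\chi_p\mathcal R)+e_p,\qquad\tn{e_p}\lesssim\Gamma\|\Omega\| .
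\]
Indeed, each term of $e_p$ has either a derivative on $\chi_p$, or a factor $\ell^2$ together with one derivative in $y$.

Apply Lemma \ref{lem:ray} to each Fourier mode of $\psi_p$, with $c=-\omega/k'$ and with $L\ell$ in place of $\ell$, where $L\ge1$. Sum over the modes and integrate in $p$. Using \eqref{resbound} and $\|\cdot\|_{*,L\ell}\le\|\cdot\|_{*,\ell}\le\|\cdot\|$, we find
\[
\|\Omega\|+(L\ell)^{-3/4}|\log L\ell|^{-1}\|\psi\|\lesssim L\ell\|\nabla_\ve\Omega\|+E+(L^{-2}+\ell)\|\Omega\| ,
\]
with a constant independent of $L$. Fix $L$ large and recall that $\ell\le\lambda^{1/4}$ is small. Together with \eqref{arnold}, this gives $\|\Omega\|+\ell\|\nabla_\ve\Omega\|\lesssim E$ and $\|\psi\|\lesssim\ell^{3/4}|\log\ell|E$. Finally, $\|\psi\|_{H_z^{3/5}}\lesssim\|\psi\|^{7/10}\|\Omega\|^{3/10}$, and $\frac34\cdot\frac7{10}>\frac{13}{25}$.
\end{proof}

\begin{theorem}\label{thm:Sq}
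If $\tau$ is even in $z$ and $\mT\tau=F+G$, then
\[
\|\tau\|+\|\nabla_\ve\tau\|\lesssim\lambda^{-1}\big(\ell\|F\|+\ell^{3/2}\|G\|_{H^{3/5}_z}\big).
\]
\end{theorem}

\begin{proof}
Let $E=\Gamma^{-1}(\|F\|+\ell^{1/2}\|G\|_{H_z^{3/5}})$ and $Y=\|\tau\|+\ell^{-1/2}\|\tau\|_{H_z^{-3/5}}$. Testing with $\tau$ gives $\ell^2\|\nabla_\ve\tau\|^2\lesssim EY$. With the windows of the previous proof,
\[
(\partial_t+s_p\partial_y)(\chi_p\tau)=\chi_p\mathcal R+\chi_pG/\rho+e_p,\qquad\mathcal R=\rho^{-1}(F+\lambda\Lambda\Delta_\ve\tau-W\tau_z),
\]
where $\tn{e_p}\lesssim\Gamma\|\tau\|$ and $\Gamma^{-1}\|\mathcal R\|_{*,\ell}\lesssim E+\ell\|\nabla_\ve\tau\|$. Apply Lemma \ref{lem:scalar} with $L\ell$ in place of $\ell$. Since $H^{3/5}\subset L^\infty$ and $L^1\subset H^{-3/5}$ in $z$, we obtain
\[
\|\tau\|+(L\ell)^{-1/2}\|\tau\|_{H_z^{-3/5}}\lesssim L\ell\|\nabla_\ve\tau\|+E+L^{-2}\|\tau\| .
\]
For $L$ fixed and large, $Y\lesssim(EY)^{1/2}+E$. Hence $Y+\ell\|\nabla_\ve\tau\|\lesssim E$.
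\end{proof}

\begin{remark}\label{rmk:loop}
The theorems are used in succession. If the right-hand side in Theorem \ref{thm:OS} has norm at most $E$, then $k\|\psi\|_{H_z^{3/5}}\lesssim\ell^{13/25-2}E$. If $G$ obeys this last bound and $\|F\|\lesssim E$ in Theorem \ref{thm:Sq}, then
\[
\|\tau\|+\|\nabla_\ve\tau\|\lesssim\lambda^{-1}\ell^{1/50}E .
\]
Thus a positive power of $\ell$ survives a coupling that costs a full derivative.
\end{remark}

\section{Application to the inviscid limit}\label{sec:app}

\subsection{Mathematical setting}

Let $N$ be a large integer, to be fixed in Proposition \ref{prop:close}. Implicit constants may depend on $N$. Take integers $M$, $m=M^{N+1}$ and $n$, and assume that
\begin{equation}\label{param}
\delta=M/m=\lambda^N,\qquad\ve=m/n\le\lambda^N,\qquad\Lambda=\nu n^2,\qquad|\Lambda-\mu|\le\lambda^N .
\end{equation}
Put $X=m(x_1,x_2)$ and $z=nx_3$, so that $\sigma=x_1$. We look for solutions of \eqref{nse} of the form
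\begin{equation}\label{ansatz}
\bv(x)=(1,h'(x_1),0)+\delta\,\bU(X,z),\qquad\bU=(U,\ve W).
\end{equation}

A field $\bu=(u,\ve w)$ is called solenoidal if $\nabla\cdot u+w_z=0$. Let $\PP$ be the orthogonal projection onto such fields. It is a Fourier multiplier in $(X,z)$, and its kernel consists of the fields $(\nabla p,\ve^{-1}p_z)$. Let $\mH$ be the space of smooth solenoidal fields of zero mean, with $u$ even and $w$ odd in $z$. For $\bu\in\mH$ we have $\Pi_0\av{u_1}=0$ and $w=-\int_0^z\nabla\cdot u$. In the estimates, $w$ therefore counts as one derivative of $u$. Set
\[
A\bu=h''u_1e_2,\qquad B(\bU,\bu)=(U\cdot\nabla+W\partial_z)\bu .
\]
For divergence-free $\f$ and $\bU\in\mH$, substitution of \eqref{ansatz} turns \eqref{nse} into
\begin{equation}\label{scaled}
\mS(\bU):=\PP\big[\partial_t\bU+\lambda A\bU+B(\bU,\bU)\big]-\lambda\Lambda\Delta_\ve\bU=\frac{\f-(h''-\nu h''')e_2}{\delta M}.
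\end{equation}
The map $\mS$ preserves $\mH$. Its derivative at $\bU$ is
\[
\mL_{\bU}\bu=\PP\big[\mT\bu+\lambda A\bu+B(\bu,\bU)\big],
\]
where $\mT$ has the coefficients $(1+\delta U_1,\xi\cdot U,W)$. We call $\bU$ admissible when these coefficients are admissible and $\|(U,W)\|_{C^5}\lesssim1$ in the variables $(X,z)$.

The operator $\partial_t-\lambda A$ is the Lie bracket with the divergence-free field $(\delta^{-1}b,0)$. It thus preserves solenoidal fields, and its adjoint preserves $\ker\PP$. Consequently,
\begin{equation}\label{lie}
(1-\PP)\partial_t\PP=\lambda(1-\PP)A\PP,\qquad\PP\partial_t(1-\PP)=-\lambda\PP A^{\mathsf T}(1-\PP).
\end{equation}
In particular, $[\partial_t,\PP]$ is bounded on each $H^j$.

The force in \eqref{scaled} will be close to $\PP\mathbf F$, where
\[
\mathbf F=\big(J^{-2}\theta_y\,b+\lambda\gamma'(\sigma)e_2,\;0\big),\qquad\theta=\sqrt2\,\vartheta(\sigma)\cos y,
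\]
and $\gamma,\vartheta$ are chosen below. Formally set $\delta=\ve=0$ and $\Lambda=\mu$, and write $v=\xi\cdot U$, $T=b\cdot U$, $w=W$. With $D=\partial_t+v\partial_y+w\partial_z$ and $g=-2h''/J^2$, the equation $\mS(\bU)=\PP\mathbf F$ becomes
\begin{equation}\label{limit}
\begin{aligned}
Dv+q_y&=\lambda\big(\mu v_{zz}+g(T-h'v)+\gamma'\big),&\qquad v_y+w_z&=0,\\
DT&=\theta_y+\lambda\big(\mu T_{zz}+h''v+h'\gamma'\big),&q_z&=0,
\end{aligned}
\end{equation}
the pressure being $q/J^2$.

\subsection{Construction of approximate solutions}\label{sub:approx}

The mean effect of the wave $\theta$ is described by the following operator on nonvanishing functions of $z$:
\[
H(V)=V^{-3}-P(V)V^{-2},\qquad P(V)=\av{V^{-3}}/\av{V^{-2}} .
\]
Note that $\av{H(V)}=0$ and $H(-V)=-H(V)$. For small $V$, put $H_\pm(V)=H(\pm1+V)$ and $\mF=-\frac12(H_++H_-)$. In the next two lemmas, all functions of $z$ are even and have zero mean, except in condition (ii) of stability.

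\begin{lemma}\label{lem:profile}
There are $a>0$ and a stable profile $V_*$, with $|V_*|\le1/4$, such that $V_*''+a\mF(V_*)=0$ and both operators $\partial_z^2\pm a\mF'(V_*)$ are invertible.
\end{lemma}

\begin{proof}
For $\av V=0$ we have $P(1+V)=1+3\av{V^2}-6\av{V^3}+O(V^4)$ and
\[
-H(1+V)=V(1+V)^{-3}+(P(1+V)-1)(1+V)^{-2}.
\]
The operator $\mF$ is the odd part of this expression, so
\[
\mF(V)=V+6\big(V^3-\av{V^2}V-\av{V^3}\big)+O(V^5).
\]
At $(V,a)=(0,1)$ the kernel of $\partial_z^2+a\mF'(V)$ is spanned by $\cos z$. For $V=\beta\cos z$, the cubic term equals $\frac32\beta^3(\cos z+\cos3z)$. Bifurcation from a simple eigenvalue \cite{CR71} gives a branch of smooth solutions
\[
V_*=\beta\cos z+\tfrac3{16}\beta^3\cos3z+O(\beta^5),\qquad a=1-\tfrac32\beta^2+O(\beta^4),
\]
with the remainder in $H^7$. Since $a'(\beta)\ne0$ for small $\beta>0$, the operator $\partial_z^2+a\mF'(V_*)$ is invertible \cite{CR73}. The operator $\partial_z^2-a\mF'(V_*)$ is close to $\partial_z^2-1$, so it is invertible too.

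Uniqueness of the branch gives $V_*(\pi-z)=-V_*(z)$. Thus $V_*$ and $V_*''$ vanish at $\pi/2$, and
\[
K_*=1+\tfrac32\beta^2(4\cos^2z-3)+O(\beta^4).
\]
As $\frac2\pi\int_0^\pi(4\cos^2z-3)\sin^2z\,dz=-2$, the lowest eigenvalue of $-\partial_z^2-K_*$ on odd functions is $3\beta^2+O(\beta^4)$. Any sufficiently small $\beta>0$ has the required properties.
\end{proof}

Fix $a$ and $V_*$. Let $\phi_+(\sigma)$ be the sum of a smooth bump supported in $(0,\pi/4)$ and of its translate by $\pi/2$, normalized by $\fint_\TT\phi_+^2\sin4\sigma\,d\sigma=2a$. Let $\phi_-=\phi_+(\cdot-\pi)$. Choose a smooth $\gamma$ with zero mean, such that $|\gamma|\le1$ and $\gamma=\pm1$ near $\operatorname{supp}\phi_\pm$. Set
\[
h=\frac\mu8\cos2\sigma,\qquad\vartheta=\mu^{-1/2}J(\phi_++\phi_-),
\]
so that $g=\mu J^{-2}\cos2\sigma$. Expressions with a factor $\vartheta$ or $\theta$ are understood to vanish off $\operatorname{supp}\vartheta$.

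\begin{lemma}\label{lem:periodic}
For small $\mu>0$, the system
\begin{equation}\label{oneD}
V_\sigma=\mu V_{zz}+g(S-h'V),\qquad S_\sigma=\mu S_{zz}+h''V+g\vartheta^2H(\gamma+V)
\end{equation}
has a smooth solution on $\TT^2$, and $\sup_\sigma\|V-V_*\|_{C^5}\to0$ as $\mu\to0$. The linearization of \eqref{oneD} at this solution has a bounded inverse from $L^2$ to $L^2_\sigma H^2_z$, which preserves smoothness.
\end{lemma}

\begin{proof}
The functions $\phi_\pm^2\cos2\sigma$ have zero mean. Let $\Phi_\pm$ be their primitives of zero mean. Integration by parts gives $\fint\Phi_\pm\cos2\sigma\,d\sigma=-a/2$. Substitute $S=R+\sum_\pm\Phi_\pm H_\pm(V)$. The second equation becomes
\[
R_\sigma=\mu R_{zz}+h''V+\sum_\pm\Phi_\pm\Big\{\mu\big[(H_\pm(V))_{zz}-H_\pm'(V)V_{zz}\big]-gH_\pm'(V)(S-h'V)\Big\}.
\]
The local terms containing $V_{zz}$ cancel in the square bracket. Hence $Y=(V,R)$ solves
\[
Y_\sigma=\mu\big(Y_{zz}+\mathcal G(\sigma,Y,\mu)\big),
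\]
where $\mathcal G$ is smooth, up to $\mu=0$, as a map from an open subset of $H^1_\sigma H^7_z$ to $H^1_\sigma H^6_z$.

Equivalently, $Y=\mathcal K_\mu\mathcal G$, where $\mathcal K_\mu$ multiplies $e^{il\sigma}\cos jz$, $j\ge1$, by $\mu/(il+\mu j^2)$. For $l\ne0$ this factor has modulus at most $\mu^{1/2}/j$. Thus $\mathcal K_\mu\to\mathcal K_0=-\partial_z^{-2}\fint d\sigma$ in the operator norm from $H^1_\sigma H^6_z$ to $H^1_\sigma H^7_z$. At $\mu=0$, the equation says that $Y$ is independent of $\sigma$ and
\[
V_{zz}+a\mF(V)=0,\qquad R_{zz}-a\mF'(V)R=\mathcal J(V),
\]
for a smooth map $\mathcal J$. By Lemma \ref{lem:profile}, this triangular system has a solution with $V=V_*$ and with invertible derivative. The implicit function theorem gives a solution for small $\mu>0$, at which the linearization is injective. The remaining assertions follow from parabolic regularity and the Fredholm alternative.
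\end{proof}

Fix $\mu$ so small that $|h'|\le1/2$, $|V|\le1/2$ and $\|V-V_*\|_{C^5}\le\eta_*/2$ for all $\sigma$. Put
\[
V_0=\gamma+V,\qquad T_0=h'\gamma+S .
\]
On $\operatorname{supp}\vartheta$ we have $|V_0|\ge1/2$, and we write $P_0=P(V_0)$ there.

\begin{prop}\label{prop:approx}
There are smooth functions $v,T,w,q$ of $(\sigma,y,z)$, with $v,T$ even and $w$ odd in $z$, that satisfy the two constraints in \eqref{limit} exactly and the other two equations up to $O(\lambda^N)$. They satisfy $\av v=\gamma$, $\Pi_0\av T=h'\gamma$ and
\begin{equation}\label{expand}
\begin{gathered}
v=V_0+O(\lambda),\qquad T=T_0+\theta/V_0+O(\lambda),\qquad w,q=O(\lambda),\\
Dv=\lambda\big(\partial_\sigma V_0+g\theta(V_0^{-1}-P_0)\big)+O(\lambda^2).
\end{gathered}
\end{equation}
All these bounds hold with any number of derivatives in $(\sigma,y,z)$.
\end{prop}

\begin{proof}
Write $v=\bar v+\lambda\tilde v$, $T=\bar T+\tilde T$, $w=\lambda\tilde w$ and $q=\lambda\tilde q$. Barred functions are independent of $y$, with $\av{\bar v}=\gamma$ and $\av{\bar T}=h'\gamma$. Functions with a tilde have zero mean in $y$ and are supported in $\sigma\in\operatorname{supp}\vartheta$. Then \eqref{limit} takes the form
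\begin{align}
&\bar v\tilde T_y=\theta_y+\lambda(\cdots),\qquad\bar v\tilde v_y+\tilde w\bar v_z+\tilde q_y=g\tilde T+\lambda(\cdots),\qquad\tilde v_y+\tilde w_z=0,\label{osc}\\
&\begin{aligned}
\bar v_\sigma&=\mu\bar v_{zz}+g(\bar T-h'\bar v)+\gamma'-\lambda\partial_z\Pi_0(\tilde w\tilde v),\\
\bar T_\sigma&=\mu\bar T_{zz}+h''\bar v+h'\gamma'-\partial_z\Pi_0(\tilde w\tilde T).
\end{aligned}\label{mean}
\end{align}
The dots are polynomials in $\lambda$, the unknowns and their derivatives. They have zero mean in $y$ and are supported in $\operatorname{supp}\vartheta$. The $z$-averages of \eqref{mean} hold identically.

Where $\bar v\ne0$, the second equation in \eqref{osc}, with a given even right-hand side $f$, is equivalent to $(\tilde w/\bar v)_z=(\tilde q_y-f)/\bar v^2$. It has a unique odd periodic solution $\tilde w$, with $\tilde q_y=\av{f\bar v^{-2}}/\av{\bar v^{-2}}$. At $\lambda=0$ we thus find $\tilde T=\theta/\bar v$, $\tilde q_y=g\theta P(\bar v)$ and
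\[
-\partial_z\Pi_0(\tilde w\tilde T)=-\Pi_0\big(\theta(\tilde w/\bar v)_z\big)=g\vartheta^2H(\bar v).
\]
Hence \eqref{mean} reduces to \eqref{oneD}, and is solved by $(\bar v,\bar T)=(V_0,T_0)$.

Now expand all unknowns in powers of $\lambda$. At order $j\ge1$, the equations \eqref{osc} determine the coefficients with a tilde as affine functions of $\bar v_j$. The linear part is the derivative of the solution map at $\lambda=0$. Then \eqref{mean} is the linearization of \eqref{oneD} for $(\bar v_j,\bar T_j)$, with a known smooth right-hand side of zero mean in $z$. It is solved by Lemma \ref{lem:periodic}. Truncating at order $N$ proves the result.
\end{proof}

Let $U^\circ=J^{-2}(Tb+v\xi)$, so that $\Pi_0\av{U^\circ}=\gamma e_2$. Define
\[
U^a=U^\circ-\delta e_2\,\partial_y^{-1}\partial_t\av{U_1^\circ},\qquad W^a=-\int_0^z\nabla\cdot U^a,\qquad\bU^a=(U^a,\ve W^a).
\]
Then $\bU^a$ belongs to $\mH$ and is admissible. With the pressure $q/J^2$, it solves the momentum equation with force $\mathbf F$ up to an error that is $O(\lambda^N)$ with all derivatives. The domain has volume $(2\pi)^3\lambda^{-N-1}$, so
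\begin{equation}\label{error}
\|\mS(\bU^a)-\PP\mathbf F\|_{12}\lesssim\lambda^{(N-1)/2}.
\end{equation}

\subsection{A priori estimates}

We first treat the linearization of \eqref{limit} at the functions of Proposition \ref{prop:approx}. Let $\mT_0=D-\lambda\mu\partial_z^2$. This is the operator $\mT$ for $\delta=\ve=0$, $\Lambda=\mu$ and the admissible coefficients $(1,v,w)$.

\begin{prop}\label{prop:limit}
Let $\dot v,\dot T$ be smooth and even in $z$, with $\av{\dot v}=0$ and $\Pi_0\av{\dot T}=0$. Put $\psi=\int_0^z\dot v$ and $\dot w=-\psi_y$. Suppose that, for some $\dot q(t,y)$,
\begin{equation}\label{linlimit}
\begin{aligned}
\mT_0\dot v+\dot vv_y+\dot wv_z+\dot q_y&=\lambda g(\dot T-h'\dot v)+F_1,\\
\mT_0\dot T+\dot vT_y+\dot wT_z&=\lambda h''\dot v+F_2 .
\end{aligned}
\end{equation}
Then $\|\dot v\|+\|\dot T\|\lesssim E:=\lambda^{-1}(\|F_1\|_{H^1_z}+\|F_2\|)$.
\end{prop}

\begin{proof}
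The coefficient $T_y$ is not small, so we first change the unknown. Set $\Theta=\theta/v^2$, $\Sigma=T-\theta/v$ and $\tau=\dot T+\Theta\dot v$. By \eqref{expand}, $\Sigma_y=O(\lambda)$. A direct computation gives
\begin{equation}\label{good}
\mT_0\tau+\dot w\Sigma_z+\Theta\dot q_y=\lambda\big(\Xi\dot v-2\mu\Theta_z\dot v_z+g\Theta\tau\big)+F_2+\Theta F_1,
\end{equation}
where
\[
\Xi=h''+\theta_\sigma v^{-2}-\mu\Theta_{zz}-g\Theta(h'+\Theta)-\lambda^{-1}\big(2\theta v^{-3}Dv+\Sigma_y\big).
\]
By \eqref{expand} again, $\Xi$ is bounded and
\begin{equation}\label{Xi}
\Pi_0\Xi=h''+g\vartheta^2\big(-3V_0^{-4}+2P_0V_0^{-3}\big)+O(\lambda).
\end{equation}
Let $Y=\|\dot v\|_{H^2_z}+\|\tau\|_{H^1_z}$. Let $Y_0$ and $Y_{\ne}$ be the same quantity for the zero mode and for the nonzero modes in $y$, and put $Y'=Y+E$. Averaging the first equation of \eqref{linlimit} in $z$ gives
\begin{equation}\label{press}
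\dot q_y=-2\av{v_z\dot w}+O_{L^2}(\lambda Y').
\end{equation}

\emph{Nonzero modes.} Differentiating the same equation in $z$, and inserting \eqref{press} in \eqref{good}, we get
\[
\mT_0\psi_{zz}-v_{zz}\psi_y=O_{L^2}(\lambda Y'),\qquad\mT_0\tau=G+O_{L^2}(\lambda Y'),\qquad G=2\Theta\av{v_z\dot w}-\dot w\Sigma_z .
\]
Let $\Pi_k$, $k=1,2,4,\dots$, be smooth dyadic projections in $y$. Their commutators with the left-hand sides are $O_{L^2}(\lambda Y)$, by \eqref{comm} and $w=O(\lambda)$. Theorem \ref{thm:OS} gives
\[
\|\Pi_k\dot v\|_{H_z^2}\lesssim\ell_kY',\qquad\|\Pi_k\dot w\|_{H_z^{3/5}}\lesssim\lambda\ell_k^{13/25-2}Y'.
\]
The last bound grows like $k^{37/100}$. For a smooth coefficient $f$, the operator $\Pi_kf\Pi_j$ has norm $O(\min\{1,k/j\})$, so $\Pi_kG$ obeys the same bound. Remark \ref{rmk:loop} yields $\|\Pi_k\tau\|_{H^1_z}\lesssim\ell_k^{1/50}Y'$. Summing over $k$,
\begin{equation}\label{nonzero}
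Y_{\ne}\lesssim\lambda^{1/200}Y'.
\end{equation}

\emph{The zero mode.} Write $\bar v=\Pi_0\dot v$ and $\bar\tau=\Pi_0\tau$. Let $\mathcal E$ denote any term of $L^2$ norm $O(Y_{\ne}+\lambda Y+E)$. Apply $\lambda^{-1}\Pi_0$ to the first equation of \eqref{linlimit} and to \eqref{good}. The functions $v_y$, $\Sigma_y$ and $w$ are $O(\lambda)$ and have zero mean in $y$. After integration by parts in $y$, all advective terms are therefore of type $\mathcal E$. Also $\Theta-\theta V_0^{-2}=O(\lambda)$, and $\dot q-\Pi_0\dot q=\mathcal E$ by \eqref{press}. The term in \eqref{Xi} that contains $V_0$ agrees with $g\vartheta^2H'(V_0)$ up to the variation of $P$. We thus obtain
\begin{align*}
\bar v_\sigma&=\mu\bar v_{zz}+g(\bar\tau-h'\bar v)+\mathcal E,\\
\bar\tau_\sigma&=\mu\bar\tau_{zz}+h''\bar v+g\vartheta^2H'(V_0)\bar v+\varsigma(\sigma)V_0^{-2}+\mathcal E .
\end{align*}
The function $\varsigma$ collects $\lambda^{-1}\Pi_0(\theta\dot q_y)$ and the variation of $P$. It is supported in $\operatorname{supp}\vartheta$.

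We do not estimate $\varsigma$, but eliminate it. Averaging in $z$ gives $\av{\bar\tau}_\sigma=\varsigma\av{V_0^{-2}}+\mathcal E$, whereas $\av{\bar\tau}=\Pi_0\av{\Theta\dot v}=\mathcal E$. Choose a smooth $\varphi(\sigma,z)$, even in $z$, with $\av\varphi=1$ and $\varphi=V_0^{-2}/\av{V_0^{-2}}$ on $\operatorname{supp}\vartheta$. Then $(\bar v,\bar\tau-\av{\bar\tau}\varphi)$ has zero mean in $z$ and solves the linearization of \eqref{oneD} with right-hand side $\mathcal E$. Lemma \ref{lem:periodic} gives $Y_0\lesssim Y_{\ne}+\lambda Y+E$. Together with \eqref{nonzero}, this proves $Y\lesssim E$.
\end{proof}

We transfer this bound to the full operator, allowing a loss of derivatives.

\begin{prop}\label{prop:low}
For $\bu\in\mH$,
\[
\|\bu\|\lesssim\lambda^{-2}\big(\|\mL_{\bU^a}\bu\|_{H^3}+\lambda^N\|\bu\|_{H^5}\big).
\]
\end{prop}

\begin{proof}
Let $\bg=\mL_{\bU^a}\bu$, $E=\|\bu\|_{H^5}+\|\bg\|_{H^3}$ and $E_0=\|\bg\|_{H^3}+\lambda^NE$. By \eqref{lie}, $\|\partial_t\bu\|_{H^3}\lesssim E$, and the pressure is given by
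\[
(\nabla p,\ve^{-1}p_z)=-(1-\PP)\big[2\lambda A\bu+B(\bU^a,\bu)+B(\bu,\bU^a)\big].
\]
This field and its $t$-derivative are $O(E)$ in $H^2$, again by \eqref{lie}. Write $\doteq$ for equality up to $O(E_0)$ in $H^1_z$, and let $p_0(t)=\Pi_0\av p$. Poincar\'e's inequality in $(y,z)$ gives $\nabla p\doteq\xi\av p_y+\delta p_0'e_1$.

Set $\dot v=\xi\cdot u-\av{\xi\cdot u}$ and $\dot T=b\cdot u-\Pi_0\av{b\cdot u}$, and define $\dot w$ as in Proposition \ref{prop:limit}. Since $\bu$ is solenoidal, $\av{\xi\cdot u}_y\doteq0$ and $-\int_0^z\nabla\cdot u\doteq\dot w$. The horizontal equation is therefore
\begin{equation}\label{horiz}
\mT_0u+(\xi\cdot u)U^\circ_y+\dot wU_z^\circ+\lambda h''u_1e_2+\xi\av p_y+\delta p_0'e_1\doteq0 .
\end{equation}
Averaging in $(y,z)$ and using $\Pi_0\av{u_1}=0$ gives $\delta p_0'\doteq0$ and $\partial_t\Pi_0\av{u_2}\doteq0$. Since $\bu$ has zero mean and the period in $t$ is $2\pi/\lambda$, it follows that
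\[
\|\Pi_0\av u\|+\|\av{\xi\cdot u}\|\lesssim\lambda^{-1}E_0 .
\]
Now take the scalar products of \eqref{horiz} with $\xi$ and $b$. The term $\partial_t(1-\Pi_0)\av{\xi\cdot u}$ can be included in $\dot q_y$. Thus $(\dot v,\dot T)$ solves \eqref{linlimit} with $\|F_1\|_{H_z^1}+\|F_2\|\lesssim\lambda^{-1}E_0$, and Proposition \ref{prop:limit} gives $\|u\|\lesssim\lambda^{-2}E_0$. The third component of $\bu$ has norm at most $\ve\|\nabla\cdot u\|\lesssim E_0$.
\end{proof}

The lost derivatives are recovered by the following gain of regularity.

\begin{prop}\label{prop:high}
If $\bU\in\mH$ is admissible, then for $\bu\in\mH$,
\[
\|\sD^{1+1/400}\bu\|_0\lesssim\lambda^{-1}E,\qquad E=\|\mL_\bU\bu\|_1+\|\bu\|_1 .
\]
\end{prop}

\begin{proof}
Write $\bu=(u,\ve w)$. Moving the terms of order zero to the right, we have
\[
\mT u+wU_z+\nabla p=G_h,\qquad\ve^2\mT w+p_z=\ve G_3,\qquad\|(G_h,G_3)\|_1\lesssim E .
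\]
Apply $-\partial_z\nabla\cdot$ to the first equation and $\Delta_X$ to the second, and add. The pressure cancels. The term $U_z\cdot\nabla w_z$ in $[\partial_z,\mT]w_z$ cancels against its opposite in $-\partial_z\nabla\cdot(wU_z)$. All other commutators involve at most two derivatives of $\bu$, and when there are two, one of them belongs to $\nabla_\ve$. Taking also the curl of the first equation, with $\omega=\nabla^\perp\cdot u$, we obtain
\begin{equation}\label{OSS}
\mT\Delta_\ve w-U_{zz}\cdot\nabla w=O_{L^2}(E),\qquad\mT\omega+U_z\cdot\nabla^\perp w=O_{L^2}(E).
\end{equation}
Note that $U_{zz}\cdot\nabla=\rho_{zz}\partial_t+V_{zz}\partial_y$ for $(\rho,V)=(1+\delta U_1,\xi\cdot U)$.

Decompose the horizontal frequencies $\eta$, apart from a bounded set, by smooth dyadic multipliers $\Pi$ supported in sets of the two types
\[
\{k/2\le|\eta_2|\le2k,\ |\eta_1|\le2|\eta_2|\},\qquad\{k/2\le|\eta_1|\le2k,\ |\eta_2|\le|\eta_1|\}.
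\]
By \eqref{comm}, $\Pi w$ and $\Pi\omega$ also satisfy \eqref{OSS}. For the commutator with $W\partial_z$ we use $\Delta_\ve w_z=-\nabla\cdot\Delta_\ve u$. Since $\nabla\cdot u=-w_z$,
\[
\|\nabla\Pi\bu\|_0\lesssim\|\Delta_\ve\Pi w\|+\|\Pi\omega\|_0 .
\]
For the first type, $\eta_2$ is the frequency in $y$. Theorem \ref{thm:OS} and Remark \ref{rmk:loop} bound the right-hand side by $C\lambda^{-1}k^{-1/200}E$.

For the second type, let $\phi$ have spectrum in the given set and satisfy $\mT\phi=F$. Test with $\phi$ and with $\partial_1\phi$. Since $\partial_t=\delta^{-1}(\partial_1+h'\partial_2)$ and $|h'|\le1/2$, we get
\[
\lambda\|\nabla_\ve\phi\|^2\lesssim\|F\|\|\phi\|,\qquad\delta^{-1}k\|\phi\|\lesssim\|F\|+k\|\phi\|+\lambda\|\phi_z\| .
\]
Hence $k\|\phi\|\lesssim\delta\|F\|$ and $\|\phi\|_0\lesssim k^{-1/2}\|F\|$. Apply this first to $\Delta_\ve\Pi w$, absorbing the term $U_{zz}\cdot\nabla\Pi w$, and then to $\Pi\omega$. This gives $\|\nabla\Pi\bu\|_0\lesssim k^{-1/2}E$. Summation over the dyadic values of $k$ completes the proof.
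\end{proof}

\begin{prop}\label{prop:close}
There is an absolute constant $C_0$ such that the following holds if $N>4C_0+4$ and $\lambda$ is small, uniformly in $\ve$ and $\Lambda$ satisfying \eqref{param}. Let $\br\in\mH$ have horizontal part $r$, with
\begin{equation}\label{small}
\|r\|_{H^{12}}\le\lambda^{N/4},\qquad\|\partial_tr\|_{H^{10}}\le\lambda .
\end{equation}
Then
\begin{enumerate}[label=(\roman*)]
\item $\|\bu\|_7\le\lambda^{-C_0}\|\mL_{\bU^a+\br}\bu\|_7$ for all $\bu\in\mH$;
\item $\|\br\|_{12}\le\lambda^{-C_0}\|\mS(\bU^a+\br)-\mS(\bU^a)\|_{12}$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{small} and Sobolev embedding, $\bU=\bU^a+\br$ is admissible, and $\|\br\|_{10}\lesssim\lambda^{N/4}$. We prove both claims together. In (i), let $j=7$ and $\bg=\mL_\bU\bu$. In (ii), let $j=12$, $\bu=\br$ and $\bg=\mL_{\bU^a}\br+\PP B(\br,\br)$.

Apply a derivative $\partial^{j-1}$ of order $j-1$ in $X$. In both cases,
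\[
\|\mL_\bU\partial^{j-1}\bu\|_1\lesssim\|\bg\|_j+\|\bu\|_j .
\]
Indeed, every commutator term contains at most $j-1$ derivatives of $\bu$. Its other factor is either a smooth bounded coefficient or a derivative of $\br$ of order at most $7$, which we estimate in $\|\cdot\|_3$. In (ii), we assign the latter role to the factor of lower order. Proposition \ref{prop:high} now gives
\begin{equation}\label{hor}
\|\sD^{j+1/400}\bu\|_0\lesssim\lambda^{-1}(\|\bg\|_j+\|\bu\|_j).
\end{equation}

Next apply $\partial_z\partial^{j-1}$, where $\partial^{j-1}$ is now any derivative of order $j-1$ in $(X,z)$, and test with $\partial_z\partial^{j-1}\bu$. The operator $\partial_t$ contributes only a commutator. In the other nonviscous terms we integrate by parts once in $z$. This gives
\[
Z:=\sum\|\nabla_\ve\partial_z\partial^{j-1}\bu\|\lesssim\lambda^{-1}(\|\bg\|_j+\|\bu\|_{H^j}).
\]
By interpolation, $\|\bu\|_{H^j}\lesssim\|\sD^j\bu\|+Z^{j/(j+1)}\|\bu\|^{1/(j+1)}$. Therefore
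\[
\|\bu\|_j\lesssim\|\sD^j\bu\|_0+Z\lesssim\lambda^{-j-1}\big(\|\bg\|_j+\|\sD^j\bu\|_0\big).
\]
Interpolate $\|\sD^j\bu\|_0$ between \eqref{hor} and $\|\bu\|_0$, and then $\|\bu\|_0\lesssim\|\bu\|_{H^1}$ between $L^2$ and $H^j$. For an absolute constant $C_1$, we obtain
\[
\|\bu\|_j\lesssim\lambda^{-C_1}(\|\bg\|_j+\|\bu\|).
\]

Finally, $\|\mL_{\bU^a}\bu-\bg\|_{H^3}\lesssim\lambda^{N/4}\|\bu\|_j$, so Proposition \ref{prop:low} gives $\|\bu\|\lesssim\lambda^{-2}(\|\bg\|_j+\lambda^{N/4}\|\bu\|_j)$. The claims follow with $C_0=C_1+3$.
\end{proof}

\subsection{The zeroth law and the convergence of statistical solutions}

For an integer $m$, let $\mathcal Y_m$ be the space of smooth divergence-free fields $\f=(f_1,f_2,0)(x_1,x_2)$ on $\TT^3$ that have zero mean and period $2\pi/m$ in $x_2$. We endow it with the $H^{13}$ norm.

\begin{theorem}\label{thm:main}
There are an integer $m$, a nonempty open set $\mathcal O\subset\mathcal Y_m$ and constants $\mu,\nu_0,C>0$ with the following property. For every $\f\in\mathcal O$ and every $\nu\in(0,\nu_0)$, the steady Navier--Stokes equations \eqref{nse} have a smooth solution $\bv^\nu$ such that
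\begin{equation}\label{zeroth}
\|\bv^\nu\|_{L^\infty}\le C,\qquad\Big|\,\nu\fint_{\TT^3}|\nabla_x\bv^\nu|^2\,dx-\mathcal D(\f)\Big|\le C\sqrt\nu,\qquad\mathcal D(\f)\ge C^{-1},
\end{equation}
where $\mathcal D(\f)$ does not depend on $\nu$. The set $\mathcal O$ contains trigonometric polynomials.

The solution has period $2\pi/n$ in $x_3$, with $n=\lfloor\sqrt{\mu/\nu}\rfloor$, and its first derivatives in $x_1,x_2$ are bounded by $C$. There is a field $\bv^0\in H^{12}(\TT^3)$, depending only on $\f$, such that
\[
\sup_x|\bv^\nu(x)-\bv^0(x_1,x_2,nx_3)|\le C\sqrt\nu,\qquad\mathcal D(\f)=\mu\fint_{\TT^3}|\partial_3\bv^0|^2\,dx .
\]
\end{theorem}

\begin{proof}
Fix $N>4C_0+4$, and then $M$ large. This fixes $\lambda$, $\delta$ and $m$. From now on $C$ may depend on these numbers. With $n=\lfloor\sqrt{\mu/\nu}\rfloor$ we have $\ve+|\Lambda-\mu|\le C\sqrt\nu$, so \eqref{param} holds for all small $\nu$.

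The field $\f^a=h''e_2+\delta M\,\PP\mathbf F$ belongs to $\mathcal Y_m$. It does not depend on $\nu$, because $\mathbf F$ does not depend on $z$. Let $\mathcal O$ be a small ball around $\f^a$. It contains the Fourier truncations of $\f^a$ of high order. Let $\mathbf e$ be the right-hand side of \eqref{scaled} minus $\mS(\bU^a)$. By \eqref{error}, if the ball and $\nu_0$ are small enough, then $\|\mathbf e\|_{12}\le\lambda^{N/2-1}$.

\emph{Existence.} Consider the equations
\begin{equation}\label{homotopy}
\mS(\bU^a+\br)-\mS(\bU^a)=\tau\mathbf e,\qquad\tau\in[0,1],
\end{equation}
in the ball $\|\br\|_{12}\le\lambda^{N/4}$ of the completion of $\mH$. For fixed $\nu$ this norm is equivalent to that of $H^{13}$. After applying $(-\lambda\Lambda\Delta_\ve)^{-1}$, the left-hand side is a compact perturbation of the identity, and solutions are smooth by elliptic regularity. By \eqref{lie}, a solution in the ball satisfies $\|\partial_t\br\|_{H^{10}}\lesssim\|\br\|_{12}+\|\mathbf e\|_{12}$. Hence \eqref{small} holds, and Proposition \ref{prop:close}(ii) gives
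\[
\|\br\|_{12}\le\tau\lambda^{N/2-1-C_0}<\lambda^{N/4}.
\]
Thus no solution lies on the boundary of the ball. For $\tau=0$ the only solution is $\br=0$, and it is nondegenerate by Proposition \ref{prop:close}(i). The Leray--Schauder degree is therefore $\pm1$, and \eqref{homotopy} has a solution $\br^\nu$ for $\tau=1$. Put $\bU^\nu=\bU^a+\br^\nu=(U^\nu,\ve W^\nu)$, and define $\bv^\nu$ by \eqref{ansatz}. Then $\bv^\nu$ solves \eqref{nse}. The bounds on $\bv^\nu$ and on its horizontal derivatives follow from Sobolev embedding.

\emph{Convergence.} Let $\nu'<\nu$, and mark by a prime the objects associated with $\nu'$, so that $\ve'\le\ve$. Insert $\widetilde\bU=(U',\ve W')$, with the pressure $p'$, in the equation for $\nu$. The horizontal residual is $\lambda(\Lambda'\Delta_{\ve'}-\Lambda\Delta_\ve)U'+O(\nu)$. With $D'=\partial_t+U'\cdot\nabla+W'\partial_z$, the vertical residual is
\[
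\ve(D'-\lambda\Lambda\Delta_\ve)W'-\frac{\ve'^2}{\ve}(D'-\lambda\Lambda'\Delta_{\ve'})W'.
\]
By \eqref{small}, both have $H^8$ norm at most $C\sqrt\nu$. Since $\mS$ is quadratic,
\[
\mS(\widetilde\bU)-\mS(\bU^\nu)=\mL_{(\widetilde\bU+\bU^\nu)/2}(\widetilde\bU-\bU^\nu).
\]
The field $U^a$ does not depend on the viscosity, so the midpoint differs from $\bU^a$ by a field satisfying \eqref{small}. Proposition \ref{prop:close}(i) gives $\|U^\nu-U'\|_{H^7}\le C\sqrt\nu$. Hence $U^\nu$ converges in $H^7$, at this rate, to some $U^0\in H^{12}$. Set
\[
\bv^0(x)=\big(b(x_1)+\delta U^0(mx_1,mx_2,x_3),\,0\big).
\]
The asserted approximation of $\bv^\nu$ follows, and
\[
\nu\fint|\nabla_x\bv^\nu|^2=\Lambda\delta^2\fint|\partial_zU^\nu|^2+O(\nu)=\mu\fint|\partial_3\bv^0|^2+O(\sqrt\nu).
\]
Finally, $\xi\cdot\partial_zU^0=\partial_zV_0+O(\lambda)$ uniformly, and $-\partial_zV_0\sim\sin z$ on $[0,\pi]$. This gives the lower bound for $\mathcal D(\f)$.
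\end{proof}

To state the consequences, let $P_\kappa$ be the projection onto wavenumbers at most $\kappa$. Let $L^2_{\sigma,\mathrm w}$ be the space of divergence-free $L^2$ fields of zero mean, with the weak topology, and denote physical time by $\mathsf t$. Following \cite{BMR16,BMR24}, a trajectory statistical solution is a tight Borel probability measure on $\mathcal C_{\rm loc}([0,\infty),L^2_{\sigma,\mathrm w})$ carried by a Borel set of solutions.

\begin{cor}\label{cor:stat}
Let $\f\in\mathcal O$ be a trigonometric polynomial with wavenumbers at most $\kappa_f$, and let $\bar\bv$ be the average of $\bv^0$ in $x_3$.
\begin{enumerate}[label=(\roman*)]
\item The energy flux through the wavenumber $\kappa$ satisfies
\[
\fint_{\TT^3}(\bv^\nu\cdot\nabla_x)\bv^\nu\cdot P_\kappa\bv^\nu\,dx=\mathcal D(\f)+O(\sqrt\nu),\qquad\text{uniformly for }\kappa_f\le\kappa<\lfloor\sqrt{\mu/\nu}\rfloor .
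\]
\item Let $\varrho_\nu$ be the law of the trajectory $\bv^\nu(x+\mathsf te_1+ae_3)-e_1$, with $a$ uniformly distributed in $\TT$. Then $\varrho_\nu$ is a trajectory statistical solution of the Navier--Stokes equations with force $\f(x+\mathsf te_1)$. Its mean energy is bounded, and its mean dissipation rate tends to $\mathcal D(\f)>0$, uniformly in time.
\item As $\nu\to0$, the whole family $\varrho_\nu$ converges, in the weak-star semicontinuity topology, to the Dirac measure at $\bar\bv(x+\mathsf te_1)-e_1$. This trajectory is not a weak solution of the Euler equations with the same force.
\end{enumerate}
\end{cor}

\begin{proof}
Test \eqref{nse} with $\bv^\nu$ and with $P_\kappa\bv^\nu$. For $\kappa\ge\kappa_f$, the flux equals $\nu\fint|\nabla_x\bv^\nu|^2-\nu\fint|\nabla_xP_\kappa\bv^\nu|^2$. If $\kappa<n$, then $P_\kappa\bv^\nu$ is independent of $x_3$, so the last term is $O(\nu)$. This proves (i).

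By Galilean invariance, the trajectories in (ii) form a compact set of smooth solutions of zero mean. Hence (ii) follows from \eqref{zeroth}.

These trajectories converge weakly to the one in (iii), uniformly in $\mathsf t$ and $a$. Every neighborhood of the limit thus has full $\varrho_\nu$-measure for small $\nu$, which proves the convergence. If the limit were a weak solution, then $\bar\bv$ would be a $C^1$ steady solution of the Euler equations with force $\f$, and so $\fint\f\cdot\bar\bv=0$. However, $\fint\f\cdot\bar\bv=\lim_{\nu\to0}\fint\f\cdot\bv^\nu=\mathcal D(\f)>0$.
\end{proof}

\begin{remark}
By \eqref{zeroth}, the Taylor wavenumber $\|\nabla_x\bv^\nu\|_{L^2}/\|\bv^\nu\|_{L^2}$ is of order $\nu^{-1/2}$, as in Kolmogorov's theory. The mean flow of $\varrho_\nu$ is independent of $x_3$ and dissipates only $O(\nu)$. The anomaly is thus carried by the fluctuations, which is the formulation proposed for infinite time in \cite{BBT}. Nothing is claimed about Kolmogorov's spectrum: the flux in Corollary \ref{cor:stat}(i) is due to a direct transfer to wavenumbers of order $\nu^{-1/2}$.
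\end{remark}

\begin{remark}
The limit trajectory in Corollary \ref{cor:stat} starts from a datum in $H^{12}$ and solves the Euler equations on no time interval. By weak-strong uniqueness \cite[Section 4.4]{Lions}, it is not a dissipative solution either. Hence, in the three-dimensional inviscid limit theorem of \cite{BMR24}, the fixed initial measure cannot be replaced by measures that converge only on $L^2_{\sigma,\mathrm w}$, even for uniformly bounded flows whose statistics are periodic in time.
\end{remark}

\end{document}
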